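\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sS}{\mathsf{S}}

\title[Sharp Local Smoothing]{Sharp Local Smoothing for Wave Equations with $C^{1,1}$ Coefficients in Dimensions Four and Higher}
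\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove local smoothing estimates with a gain of $1/p-\eps$ derivatives for wave equations in dimension $d\geq4$ whose coefficients are Lipschitz in time and $C^{1,1}$ in space. They hold down to the Minicozzi--Sogge exponent, below which they fail even for smooth coefficients. As consequences we obtain the local smoothing conjecture on compact manifolds in all even dimensions $d\geq4$, and local smoothing for the structured Lipschitz coefficients of Frey and Mesfun. The main ingredient is a two-ends incidence estimate for light rays, proved without polynomial partitioning.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

This article determines the critical exponent for local smoothing of rough wave equations in spatial dimension $d\geq4$. We study
\begin{equation}\label{eq:wave}
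(D_t^2-P(t,x,D_x))u=0,\qquad u(0)=u_0,\quad D_tu(0)=u_1,
\end{equation}
on $\R\times\R^d$, where $D=-\ii\partial$ and
\[
P(t,x,D_x)=\sum_{i,j=1}^d g^{ij}(t,x)D_{x_i}D_{x_j}+\sum_{i=1}^d b^i(t,x)D_{x_i}.
\]

Strichartz estimates without loss hold for $C^{1,1}$ coefficients by the work of Smith \cite{Sm} and Tataru \cite{Ta}, and they fail in general at any lower H\"older regularity \cite{ST}. Frey--Schippa \cite{FS} and Frey--Mesfun \cite{FM} recover them for Lipschitz coefficients with a product structure. Sharp fixed-time $L^p$ estimates are also known for structured coefficients \cite{FP}, and for $C^{1,1}$ coefficients in a range of $p$ \cite{HR}. These results raise the question whether the finer $L^p$ theory of the wave equation survives at the same regularity.

The central problem of that theory is local smoothing. For smooth coefficients and $p\geq2$, the solution at a fixed time loses $(d-1)(\frac12-\frac1p)$ derivatives in $L^p$ \cite{SSS}. Sogge \cite{So} conjectured that, for $p$ large enough, integration in time reduces the loss to any number greater than
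\[
\alpha(p):=(d-1)\Big(\frac12-\frac1p\Big)-\frac1p .
\]
A focusing wave shows that one cannot go below $\alpha(p)$. For variable coefficients, Minicozzi and Sogge \cite{MS} constructed smooth metrics for which this gain is impossible when $p<p_d$, where
\begin{equation}\label{eq:pd}
p_d:=2+\frac{4}{2d-2-k}=\begin{cases}2+\frac{8}{3d-3},& d\text{ odd},\\[2pt] 2+\frac{8}{3d-2},& d\text{ even},\end{cases}
\qquad k:=\Big\lfloor\frac{d-1}{2}\Big\rfloor .
\end{equation}
The local smoothing conjecture on manifolds asserts that the gain holds for all $p\geq p_d$; see \cite[Conjecture~1.2]{GHLW}. We reach this exponent under the following hypothesis.

\begin{assumption}\label{ass}
The matrix $g=(g^{ij})$ is real and symmetric. For some $\Lambda\geq1$ we have $g\geq\Lambda^{-1}\mathrm{Id}$ and
\[
|g|+|\partial_tg|+|\nabla_xg|+|\nabla_x^2g|+|b|+|\nabla_xb|\leq\Lambda\quad\text{almost everywhere}.
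\]
\end{assumption}

\begin{theorem}[Sharp Local Smoothing]\label{thm:main}
Let $d\geq4$, $p_d\leq p<\frac{2(d+1)}{d-3}$, $\alpha>\alpha(p)$, $0<\sigma\leq1$ and $T_*>0$. Under Assumption~\ref{ass}, the finite energy solution of \eqref{eq:wave} with Schwartz data satisfies
\begin{equation}\label{eq:main}
\|u\|_{L^p([0,T_*];W^{\sigma-\alpha,p}(\R^d))}\lesssim\|u_0\|_{W^{\sigma,p}}+\|u_1\|_{W^{\sigma-1,p}} .
\end{equation}
The constant depends only on $d,p,\alpha,\sigma,T_*$ and $\Lambda$.
\end{theorem}

Since $\alpha(p_d)<\frac16$, at the critical exponent one may take $\sigma=\alpha$. This gives the usual bound in $L^p([0,T_*]\times\R^d)$. The theorem has two consequences.

\begin{corollary}[Local Smoothing on Manifolds]\label{cor:manifold}
Let $(M,\mathrm g)$ be a smooth closed Riemannian manifold of dimension $d\geq4$. For $p_d\leq p<\infty$ and $\alpha>\alpha(p)$, solutions of $\partial_t^2u=\Delta_{\mathrm g}u$ satisfy
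\[
\|u\|_{L^p([0,T_*]\times M)}\lesssim\|u(0)\|_{W^{\alpha,p}(M)}+\|\partial_tu(0)\|_{W^{\alpha-1,p}(M)} .
\]
\end{corollary}

\begin{corollary}[Structured Lipschitz Coefficients]\label{cor:structured}
Let $P=\sum_jb_j(t)L_j$, where $L_j=D_{x_j}a_j(x_j)D_{x_j}$ for all $j$ or $L_j=a_j(x_j)D_{x_j}^2$ for all $j$. Assume that the $a_j$ and $b_j$ are Lipschitz and bounded above and below by positive constants, and that $\|(\log a_j)'\|_{L^1}<4$. Put $L=\sum_jL_j$. For $d,p,\alpha$ as in Theorem~\ref{thm:main},
\[
\|u\|_{L^p([0,T_*]\times\R^d)}\lesssim\|(1+L)^{\alpha/2}u_0\|_p+\|(1+L)^{(\alpha-1)/2}u_1\|_p .
\]
\end{corollary}

Let us compare these results with the literature. For smooth metrics, Beltran--Hickman--Sogge \cite{BHS} proved the conjecture for $p\geq\frac{2(d+1)}{d-1}$, using the decoupling theorem of Bourgain--Demeter \cite{BD}. The case $d=2$ was settled by Guth--Wang--Zhang \cite{GWZ} in the plane and by Gao--Liu--Miao--Xi \cite{GLMX} on surfaces. Gan--He--Li--Wu \cite{GHLW} settled all odd dimensions. In even dimensions they reached
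\[
p\geq2+\frac{8}{3d-2-\omega(d)},\qquad \omega(d)=\frac{4(7d-2)}{3d^2+5d+14};
\]
see also \cite{XW} for a further study of their method. For $d\geq4$ their proof uses $k$-broad estimates. These rest on polynomial partitioning, which requires a high degree of smoothness. For the flat metric, where the conjectured range is larger, see the recent preprint \cite{OAI}; we do not use it.

For rough coefficients, the closest work is that of Rozendaal--Schippa \cite{RS}. For time-independent $C^{1,1}$ coefficients they prove sharp $L^p$--$L^q$ estimates in a region with $p<q$, and a partial gain when $p=q$. Theorem~\ref{thm:main} gives the full gain on the diagonal, down to the optimal exponent, and allows Lipschitz dependence on time.

Our result has limits. It is local in time and excludes the endpoint $\alpha=\alpha(p)$. The upper bound on $p$ comes from the treatment of the high frequencies of $g$, and we do not claim that it is necessary. The dimensions $d=2,3$ are not treated, because the final interpolation \eqref{eq:holder} requires $p_d-2\leq\frac4{d+1}$.

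\subsection{Methods}
We expand the solution in wave packets transported by the Hamiltonian flow, as in \cite{Sm}. As in \cite{HR}, the rough part of the equation is treated as a forcing term in a space that is invariant under the flow. Our norm is a multiscale one, modelled on the wave envelopes of \cite{GWZ} and the wave packet density of \cite{GHLW}.

For sums of packets we follow the scheme of Wang--Wu \cite{WW} and \cite{GHLW}. It combines a two-ends induction, a refined decoupling inequality in the spirit of \cite{GIOW}, and an $L^2$ bound. We prove refined decoupling for $C^{1,1}$ coefficients by freezing them in a moving frame. The $L^2$ bound comes from the energy flux through null hyperplanes, an idea from Wolff's work \cite{Wo}. It reduces the problem to counting pairs of light rays that meet.

That count, Theorem~\ref{thm:incidence}, is the main new ingredient. We prove it by passing from short to long time scales. At each scale there are two cases. If the rays through a point have few directions, we pass to a narrower family. If they have many, we show that the rays fill a large set. For this we project along one light ray, which turns the cone of directions into a Euclidean space, and apply an $L^2$ estimate for the X-ray transform. The latter is an instance of the Fourier method of Falconer \cite{Fa} and Guth--Solomon--Wang \cite{GSW}, after a generic projection as in \cite{BFR}. The choice of scales is in the spirit of Keleti--Shmerkin \cite{KS}. Scales at which a ray has few relevant times are crossed with Bourgain's bush argument \cite{Bo}. Each step uses only a flat approximation on a small region or the linear separation of rays. This is why two derivatives suffice.

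\subsection{Outline}
Section~\ref{sec:prelim} introduces rays, wave packets and norms. Section~\ref{sec:parametrix} constructs the parametrix, and Section~\ref{sec:decoupling} proves the decoupling and flux estimates. In Section~\ref{sec:smoothing} we deduce the main results from the incidence estimate, whose proof is given in Section~\ref{sec:incidence}.

\subsection{Notation}
The frequency $\lambda$ is large and $\delta:=\lambda^{-1/2}$. A function has \emph{frequency $\lambda$} if its Fourier transform is supported where $|\xi|\simeq\lambda$. Implicit constants may depend on $d,p,\Lambda$, on the fixed cutoffs, and on a small parameter $\eps$. A constant $C$ in an exponent, or in an expression such as $C\eps\log\lambda$, depends only on $d$. We write $A\lessapprox B$ for $A\lesssim(\log\lambda)^{C_\eps}B$. A quantity is \emph{negligible} if it is $O(\lambda^{-N})$ for every $N$.

\section{Preliminaries}\label{sec:prelim}

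It suffices to prove Theorem~\ref{thm:main} for smooth coefficients with bounded derivatives, with a constant depending only on the stated parameters. Indeed, mollification preserves Assumption~\ref{ass}, and the solutions converge in $C([0,T_*];H^1)$ by the classical energy estimates. After a dilation we may also assume that
\[
|\partial_tg|+|\nabla_xg|+|\nabla^2_xg|\leq c_0,
\]
with $c_0=c_0(d,\Lambda)$ small. Until Subsection~\ref{sub:main}, all times lie in $[0,1]$.

\subsection{Light Rays}
Put $a(t,x,\xi):=(g(t,x)\xi\cdot\xi)^{1/2}$ and $Z:=\R^d\times S^{d-1}$. A \emph{ray} is a solution $\gamma=(x_\gamma,\omega_\gamma)$ in $Z$ of
\begin{equation}\label{eq:ray}
\dot x=\nabla_\xi a(t,x,\omega),\qquad \dot\omega=-\nabla_xa+(\nabla_xa\cdot\omega)\omega .
\end{equation}
For $z=(x,\omega)$, $z'=(x',\omega')$ and $0<T\leq1$, set
\[
y:=x-x',\quad \zeta:=\omega-\omega',\quad r:=\tfrac12\,y\cdot(\omega+\omega'),\qquad \rho_T(z,z'):=|\zeta|+\frac{|y|}T+\Big(\frac{|r|}T\Big)^{1/2}.
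\]
This is a doubling quasi-metric. Its ball of radius $s\leq1$ is comparable to the set
\[
\{|\zeta|\leq s,\ |y|\leq Ts,\ |y\cdot\omega|\leq Ts^2\},
\]
and has measure $\simeq T^ds^{2d}$. We write $\rho:=\rho_1\leq\rho_T$. Unless stated otherwise, balls and distances refer to $\rho$, and for rays they are taken at time $0$.

\begin{lemma}[Relative Motion]\label{lem:motion}
For two rays we have
\begin{equation}\label{eq:relative}
\begin{gathered}
|\dot\zeta|\lesssim c_0(|y|+|\zeta|),\qquad \dot y=\nabla_\xi a(t,x,\omega)-\nabla_\xi a(t,x,\omega')+O(c_0|y|),\\
|\dot r|\lesssim|r|+|y|^2+|y||\zeta|+|\zeta|^3 .
\end{gathered}
\end{equation}
Moreover:
\begin{enumerate}[label=(\alph*)]
\item Their $\rho_T$-distance changes by at most a bounded factor on a time interval of length $T$.
\item If $|y(t_1)|,|y(t_2)|\leq\eta$, then $|\zeta(t_1)|\lesssim\eta/|t_1-t_2|$.
\end{enumerate}
\end{lemma}

\begin{proof}
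The first two statements in \eqref{eq:relative} follow from \eqref{eq:ray}. Let a bar denote the average over the two rays. Euler's relation gives
\[
\dot r=\big[a(z)-a(z')-\overline{\nabla_\xi a}\cdot\zeta-\overline{\nabla_xa}\cdot y\big]+\overline{(\nabla_xa\cdot\omega)\omega}\cdot y .
\]
The last term is $O(|r|+|y||\zeta|)$. The bracket is the error of the trapezoidal rule. This rule is exact for quadratic functions, and $\nabla_\xi^2a$ is Lipschitz. So for $|\zeta|\leq1$ the bracket is $O(|y|^2+|y||\zeta|+|\zeta|^3)$. For $|\zeta|\geq1$ this bound is trivial.

Gronwall's inequality for $|\zeta|^2+|y|^2/T^2+|r|/T$ gives (a). For (b) we may assume $\eta\leq|\zeta(t_1)|$. Then $|y|\lesssim|\zeta(t_1)|$ and $|\zeta-\zeta(t_1)|\lesssim c_0|\zeta(t_1)|$ at all times. Since $a$ is a Euclidean norm in $\xi$, we have $(\nabla_\xi a(\omega)-\nabla_\xi a(\omega'))\cdot\zeta\gtrsim|\zeta|^2$. Hence $\dot y\cdot\zeta(t_1)\gtrsim|\zeta(t_1)|^2$, and we integrate from $t_1$ to $t_2$.
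\end{proof}

\subsection{Wave Packets}
Let $\delta\leq\theta\leq1$ and $T=(\lambda\theta^2)^{-1}$. A \emph{molecule of aperture $\theta$ at $(x_0,\omega)$} is a function $m$ of frequency $\lambda$, with $\widehat m$ supported within angle $O(\theta)$ of $\omega$, such that for all $N$
\[
|m(x)|\lesssim_N(\lambda^d\theta^{d-1})^{1/2}\big(1+\lambda\theta|x-x_0|+\lambda|(x-x_0)\cdot\omega|\big)^{-N}.
\]
A family of points or rays is \emph{sparse} if each $\rho_T$-ball of radius $\theta$ contains $O(1)$ of them. For molecules at a sparse family, Schur's test gives
\begin{equation}\label{eq:bessel}
\Big\|\sum c_\gamma m_\gamma\Big\|_2^2\lesssim\sum|c_\gamma|^2,\qquad \sum|\langle f,m_\gamma\rangle|^2\lesssim\|f\|_2^2 .
\end{equation}
Fix a real $\psi\in C_c^\infty((0,\infty))$ and a real even $\varphi\in C_c^\infty((-1,1))$ equal to $1$ near $0$. The \emph{wave packet} at $z=(x,\omega)$ is the molecule given by
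\[
\widehat{\phi^\theta_z}(\xi):=(\lambda^d\theta^{d-1})^{-1/2}\ee^{-\ii x\cdot\xi}\,\psi\Big(\frac{|\xi|}\lambda\Big)\varphi\Big(\theta^{-1}\Big|\frac\xi{|\xi|}-\omega\Big|\Big).
\]
If $\psi(|\xi|/\lambda)=1$ on the support of $\widehat f$, then rotation invariance gives
\begin{equation}\label{eq:reproduce}
f=c\lambda^d\int_Z\langle f,\phi^\theta_z\rangle\phi^\theta_z\dd z,\qquad c\simeq1 .
\end{equation}
For a ray we write $\phi^\theta_\gamma(t):=\phi^\theta_{\gamma(t)}$. When no aperture is mentioned, it is $\theta=\delta$.

Let $\sS^m$ be the class of operators whose symbols are supported in $|\xi|\simeq\lambda$, have $\xi$-derivatives of order $l$ bounded by $O(\lambda^{m-l})$, and have $x$-frequencies of size $O(\lambda^{1/2})$. Operators in $\sS^0$ map molecules to molecules and are bounded on $L^p$.

\subsection{An Adapted Scale of Norms}
Let $p\geq2$ and $\beta:=(d+1)(\frac12-\frac1p)$. For dyadic $s\in[\delta,1]$, let $(\chi_\nu)$ be a smooth conic partition of unity adapted to caps of radius $s$. For each $\nu$, tile $\R^d$ by boxes $U$ of length $s^2$ in the direction of the cap and of length $s$ in the other directions. For $f$ of frequency $\lambda$, and for a sequence $c$ indexed by a sparse family $(z_\gamma)$, put
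\[
\|f\|_{(s)}:=s^{-\beta}\Big(\sum_{\nu,U}\|\chi_\nu(D)f\|_{L^2(U)}^p\Big)^{\frac1p},\qquad
\|c\|_{(s)}:=s^{-\beta}\Big(\sum_B\Big(\sum_{z_\gamma\in B}|c_\gamma|^2\Big)^{\frac p2}\Big)^{\frac1p}.
\]
Here $B$ runs over a boundedly overlapping cover of $Z$ by balls of radius $s$. In both cases let $\|\cdot\|_X:=\max_s\|\cdot\|_{(s)}$. By Lemma~\ref{lem:motion}(a), the sequence norms change by a bounded factor under the flow. The norm $\|f\|_{(1)}$ is equivalent to the norm of $\ell^pL^2$ over unit cubes.

\begin{lemma}[Properties of the Norms]\label{lem:norms}
Let $f$ have frequency $\lambda$.
\begin{enumerate}[label=(\alph*)]
\item For molecules at a sparse family, $\|\sum c_\gamma m_\gamma\|_{(s)}\lesssim\|c\|_{(s)}$ and $\|(\langle f,m_\gamma\rangle)\|_{(s)}\lesssim\|f\|_{(s)}$.
\item We have $\|f\|_X\lesssim\|f\|_p$, and $\|f\|_{(s)}\lesssim(s'/s)^\beta\|f\|_{(s')}$ for $s\leq s'$.
\item If $\widehat w$ is supported in $|\xi|\leq\lambda\theta$ with $\delta\lesssim\theta\ll1$, then $\|wf\|_X\lesssim(\theta/\delta)^\beta\|w\|_\infty\|f\|_X$. Operators in $\sS^0$ are bounded on $X$.
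\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $B$ have centre $(x_0,\omega_0)$, and put
\[
W:=\big(1+s^{-2}|x-x_0|^2+s^{-4}|(x-x_0)\cdot\omega_0|^2\big)^N .
\]
Multiplication by this polynomial preserves Fourier supports. So $Wm_\gamma$ and $W\chi_\nu(D)m_\gamma$ are molecules if $z_\gamma\in B$, and only $O(1)$ indices $\nu$ occur. By \eqref{eq:bessel},
\[
\Big\|W\chi_\nu(D)\sum_{z_\gamma\in B}c_\gamma m_\gamma\Big\|_2^2\lesssim\sum_{z_\gamma\in B}|c_\gamma|^2,\qquad
\sum_{z_\gamma\in B}|\langle f,m_\gamma\rangle|^2\lesssim\sum_{\nu\text{ near }B}\|W^{-1}\chi_\nu(D)f\|_2^2 .
\]
Summing over $B$ gives (a).

(b) H\"older's inequality gives $\|f\|_{(s)}^p\lesssim\sum_\nu\|\chi_\nu(D)f\|_p^p$. This is $O(\|f\|_p^p)$ by interpolation between $p=2$ and $p=\infty$. The second claim holds for sequences because $\ell^2\subset\ell^p$. It transfers to functions by (a) and \eqref{eq:reproduce}, since the integral there is an average of sums over sparse families.

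(c) Translations are uniformly bounded for $\|\cdot\|_{(s)}$, hence so are convolutions with $L^1$ kernels. If $s\gtrsim\theta$, multiplication by $w$ couples only $O(1)$ neighbouring sectors. Thus $\|wf\|_{(s)}\lesssim\|w\|_\infty\|f\|_{(s)}$. For smaller $s$ use (b). An operator in $\sS^0$ is an integrable superposition of translations followed by such multiplications with $\theta\simeq\delta$.
\end{proof}

\section{Parametrix Construction}\label{sec:parametrix}

Let $a^\lambda$ be obtained from $a$ by smoothly truncating the $x$-frequencies at $\lambda^{1/2}$ with a real even cutoff. Put $A:=a^\lambda(t,x,D)$, acting on functions of frequency $\lambda$. Then $a^\lambda-a=O(1)$ for $|\xi|\simeq\lambda$, with the corresponding bounds for $\xi$-derivatives. Since $\nabla_xa^\lambda=O(\lambda)$, the first order symbolic calculus gives $A^*-A\in\sS^0$.

Fix a ray $\gamma_0=(x_0,\omega_0)$ and a time $t_0$, and put $\omega_*:=\omega_0(t_0)$. Define rotations $\Theta(t)$ by
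\[
\dot\Theta=\Omega\Theta,\qquad\Theta(t_0)=\mathrm{Id},\qquad\Omega h:=(\omega_0\cdot h)\dot\omega_0-(\dot\omega_0\cdot h)\omega_0 .
\]
Then $\Theta(t)\omega_*=\omega_0(t)$. We write $\tilde u(t,y):=u(t,x_0(t)+\Theta(t)y)$.

Let $\Gamma_s$ be the set of $\eta$ with $|\eta|\simeq\lambda$ that lie within angle $O(s)$ of $\omega_*$. We say that a symbol is $O(B)$ on $\Gamma_s$ if it is bounded by $B$, each derivative $\omega_*\cdot\nabla_\eta$ gains $\lambda^{-1}$, and each other $\eta$-derivative gains $(\lambda s)^{-1}$.

\begin{lemma}[Moving Frame]\label{lem:frame}
We have $((\partial_t+\ii A)u)^\sim=(\partial_t+\ii\Phi^\sharp(t,y,D))\tilde u$, where on $\Gamma_s$
\[
\Phi^\sharp=\Phi_t(\eta)+O\big(1+\lambda s|y|+\lambda|y|^2+\lambda|y\cdot\omega_*|\big).
\]
Here $\Phi_t(\eta):=a(t,x_0,\Theta\eta)-\nabla_\xi a(t,x_0,\omega_0)\cdot\Theta\eta$. On $\Gamma_s$ we have $\Phi_t=O(\lambda s^2)$ and $\Phi_t-\Phi_{t_0}=O(\lambda s^2|t-t_0|)$.
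\end{lemma}

\begin{proof}
With $h=\Theta y$ and $\xi=\Theta\eta$, the chain rule gives
\[
\Phi^\sharp=a^\lambda(t,x_0+h,\xi)-\dot x_0\cdot\xi-\Omega h\cdot\xi .
\]
By \eqref{eq:ray}, $\Omega h\cdot\xi=(\nabla_xa(t,x_0,\omega_0)\cdot h)\,\omega_0\cdot\xi+O(\lambda|\omega_0\cdot h|)$. Taylor's formula in $h$ now yields
\[
\Phi^\sharp=\Phi_t+h\cdot\big[\nabla_xa(t,x_0,\xi)-\nabla_xa(t,x_0,\omega_0)\,\omega_0\cdot\xi\big]+O\big(1+\lambda|h|^2+\lambda|\omega_0\cdot h|\big).
\]
The bracket is homogeneous of degree one and vanishes for $\xi=\omega_0$, so it is $O(\lambda s)$. The function $\Phi_t$ is homogeneous, vanishes to second order at $\omega_*$, and is Lipschitz in $t$ together with its $\eta$-derivatives. This gives the last two claims.
\end{proof}

A wave packet is constant in the frame of its own ray. Lemma~\ref{lem:frame} with $s=\theta$ therefore shows that
\begin{equation}\label{eq:approx}
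(\lambda\theta^2)^{-1}(\partial_t+\ii A)\phi^\theta_\gamma(t)\quad\text{is a molecule of aperture $\theta$ at }\gamma(t).
\end{equation}
The same holds with $A^*$ in place of $A$.

\begin{proposition}[Representation by Wave Packets]\label{prop:rep}
Let $I=[t_0,t_0+T]$ and $\theta=(\lambda T)^{-1/2}$. Let $(\partial_t+\ii A)v=h$ on $I$, where $\psi(|\xi|/\lambda)=1$ on the support of $\widehat{v}(t)$. Then $v$ is an integral, against a measure of bounded mass, of functions
\[
\mathbf 1_{t\geq t'}\sum_\gamma c_\gamma\phi^\theta_\gamma(t),\qquad c_\gamma=\langle v(t'),m_\gamma\rangle+T\langle h(t'),m'_\gamma\rangle .
\]
Here the rays form a sparse family, and $m_\gamma,m_\gamma'$ are molecules of aperture $\theta$ at $\gamma(t')$. The time $t'$ either equals $t_0$, in which case $m'_\gamma=0$, or is distributed according to $T^{-1}\dd t'$ on $I$.
\end{proposition}

\begin{proof}
Apply \eqref{eq:reproduce} to $v(t)$, and parametrize $Z$ by the rays starting at time $t_0$. The Jacobian $\mathcal J$ and its time derivative are bounded, because the vector field in \eqref{eq:ray} is Lipschitz. Partition $Z$ into sets comparable to $\rho_T$-balls of radius $\theta$. They have measure $\simeq\lambda^{-d}$. Choose a uniformly distributed point in each. Then $v(t)$ is the expectation of $\sum c_\gamma(t)\phi^\theta_\gamma(t)$, where $c_\gamma(t)$ is a bounded constant times $\mathcal J\langle v(t),\phi^\theta_\gamma(t)\rangle$. We have
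\[
\partial_t\langle v,\phi^\theta_\gamma\rangle=\langle h,\phi^\theta_\gamma\rangle+\langle v,(\partial_t+\ii A^*)\phi^\theta_\gamma\rangle .
\]
Write $c_\gamma(t)=c_\gamma(t_0)+\int_{t_0}^t\dot c_\gamma$, and use \eqref{eq:approx} with $\lambda\theta^2=1/T$.
\end{proof}

Next we compare with a constant coefficient equation. Let $\delta\leq s\ll1$ and $(\lambda s^2)^{-1}\lesssim T\lesssim\delta/s$. Let $I=[t_0,t_0+T]$ and $\varrho\geq1$. Choose a Schwartz function $\chi$ adapted to the box
\[
\{|y|\leq\varrho Ts,\ |y\cdot\omega_*|\leq\varrho Ts^2\},
\]
with $\chi\geq1$ on the box and $\widehat\chi$ supported in a small multiple of the dual box. Let $W$ be a weight equal to $1$ on the box that decays away from it to any prescribed order. Put $\Phi:=\Phi_{t_0}$.

\begin{lemma}[Freezing the Coefficients]\label{lem:freeze}
Let $u=\sum c_\gamma\phi_\gamma$, where all rays are at distance $O(s)$ from $\gamma_0$. Put $F:=(\partial_t+\ii A)u$ and $v:=\chi\tilde u$. Then for $t\in I$ and $1\leq q<\infty$,
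\[
\|v(t)\|_q+T\|(\partial_t+\ii\Phi(D))v(t)\|_q\lesssim\varrho^2\big\|W(|\tilde u(t)|+T|\tilde F(t)|)\big\|_q .
\]
The directions $\Theta^{-1}\omega_\gamma$ vary by $O(\delta)$ on $I$.
\end{lemma}

\begin{proof}
We have
\[
(\partial_t+\ii\Phi(D))v=\chi\tilde F-\ii\chi\,(\Phi^\sharp-\Phi)(t,y,D)\tilde u+\ii[\Phi(D),\chi]\tilde u ,
\]
and $\tilde u$ has Fourier support in $\Gamma_s$. Note that $\lambda Ts^2\lesssim1/T$. By Lemma~\ref{lem:frame}, $\Phi^\sharp-\Phi=O(\varrho^2/T)$ on the box, with quadratic growth away from it.

The kernel of a symbol that is $O(1)$ on $\Gamma_s$ is dominated by an $L^1$-normalized weight adapted to $\{|y|\leq(\lambda s)^{-1},|y\cdot\omega_*|\leq\lambda^{-1}\}$. This is the box shrunk by the factor $\varrho\lambda Ts^2\gtrsim1$. The bound for the second term follows. Across this smaller box, $\chi$ varies by $O((\lambda Ts^2)^{-1})$. Since $\Phi=O(\lambda s^2)$, the commutator has size $O(1/T)$. Finally, $\Theta^{-1}\omega_\gamma$ has derivative $O(s)$ by \eqref{eq:relative}, and $Ts\lesssim\delta$.
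\end{proof}

\section{Decoupling and Flux Estimates}\label{sec:decoupling}

Fix a small $\eps>0$ with $1/\eps\in\mathbb N$, and put
\[
R:=\lambda^\eps,\qquad K:=\lambda^{\eps^2},\qquad R_0:=\lambda^{\eps^4},\qquad H:=\delta^{-(d+1)},\qquad q:=\tfrac{2(d+1)}{d-1}.
\]
Thus $\|\phi_\gamma\|_\infty^2\lesssim H$. Let $\cT$ be a sparse family of rays in a ball of radius $O(1)$, and let $|c_\gamma|\leq1$. For $\cS\subset\cT$ put $u_\cS:=\sum_{\gamma\in\cS}c_\gamma\phi_\gamma$ and $F_\cS:=(\partial_t+\ii A)u_\cS$. Define the planks
\[
P_\gamma(R'):=\{(t,x):|x-x_\gamma(t)|\leq R'\delta,\ |(x-x_\gamma(t))\cdot\omega_\gamma(t)|\leq R'\delta^2\},\qquad P_\gamma:=P_\gamma(R),
\]
and the multiplicity $n_\cS:=\max(1,\sum_{\gamma\in\cS}\mathbf 1_{P_\gamma})$. Outside $P_\gamma(R_0)$ the packet $\phi_\gamma$ and its error are negligible, also in $L^p$ norms. We omit negligible terms. If $P_\gamma$ and $P_{\gamma'}$ meet at time $t$, then at that time
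\begin{equation}\label{eq:meet}
|y|\lesssim R\delta,\qquad |r|\lesssim R\delta(\delta+|\zeta|).
\end{equation}

Let $s_l:=K^{-l}$, and let $l_*$ be the first index with $s_{l_*}\leq R^2\delta$. Choose nested partitions $\cP_l$ of $\cT$, $1\leq l\leq l_*$, into classes of diameter $O(s_l)$, such that each ball of radius $s_l$ meets $O(1)$ classes of $\cP_l$.

We use \cite[Theorem~1.2]{BD}. It states that if $\widehat G$ is supported in the $N^{-1}$-neighbourhood of the truncated light cone in $\R^{1+d}$, and $G_\nu$ are its parts in sectors of aperture $N^{-1/2}$, then $\|G\|_q\lesssim_\eta N^\eta(\sum\|G_\nu\|_q^2)^{1/2}$ for every $\eta>0$.

Up to a linear term and a linear change of variables, $\Phi(\eta)$ is $|\eta|$. Let $f_\nu$ have frequency $\lambda$ and Fourier supports in boundedly overlapping sectors of aperture $O((\lambda T)^{-1/2})$. On each such sector, $\ee^{-\ii t\Phi(D)}$ has $L^q$ norm at most polynomial in $1+|t|/T$. Inserting a time cutoff with compact Fourier support, we obtain
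\begin{equation}\label{eq:BD}
\Big\|\sum_\nu\ee^{-\ii t\Phi(D)}f_\nu\Big\|_{L^q([-T,T]\times\R^d)}\lesssim R_0T^{1/q}\Big(\sum_\nu\|f_\nu\|_q^2\Big)^{1/2}.
\end{equation}

\begin{proposition}[Refined Decoupling]\label{prop:decoupling}
For every $\cS\subset\cT$,
\[
\int_0^1\!\!\int|u_\cS|^q\,(Hn_\cS)^{1-q/2}\dd x\dd t\lesssim R^C\,\#\cS .
\]
\end{proposition}

\begin{proof}
We may assume $\cS=\cT$. Put $R_l:=2^{-l}R$. For $\square\in\cP_l$, define $n_\square$ using the planks $P_\gamma(R_l)$, and set
\[
E_l:=\sum_{\square\in\cP_l}\iint|u_\square|^q(Hn_\square)^{1-q/2}.
\]
The left-hand side in the proposition is $O(K^CE_1)$. Classes of $\cP_{l_*}$ have $O(R^C)$ elements, so $E_{l_*}\lesssim R^C\#\cT$. Since $l_*\leq\eps^{-2}$, it suffices to show
\begin{equation}\label{eq:step}
E_l\lesssim R_0^C\big(E_{l+1}+R^C\#\cT\big).
\end{equation}

\textbf{Step 1: Cells.} Fix $\square\in\cP_l$, and let $s=s_l$ and $T\simeq(\lambda s_{l+1}^2)^{-1}$. Split $[0,1]$ into intervals $I$ of length $T$. At the start of each, choose a maximal $s$-separated set for $\rho_T$. Keep the rays $\gamma_0$ through this set that are at distance $O(s)$ from $\square$. For each of them, let $Q$ be the region over $I$ described by the box of Lemma~\ref{lem:freeze}, with $\varrho$ a large constant. Let $Q^*$ be the corresponding region with $\varrho=R_0$. By Lemma~\ref{lem:motion}(a), the cells $Q$ cover the planks $P_\gamma(R_0)$, $\gamma\in\square$, and the $Q^*$ have overlap $O(R_0^C)$.

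For $\gamma\in\square$, the function $(x-x_\gamma)\cdot\omega_\gamma$ varies on $Q^*$ by $O(R_0Ts^2)=O(R_0K^2\delta^2)$. Indeed, along $\gamma_0$ it equals $r-\frac12y\cdot\zeta$, which has derivative $O(s^2)$ by \eqref{eq:relative}. Also $x-x_\gamma$ varies by $O(R_0\delta)$. Hence, if $P_\gamma(R_{l+1})$ meets $Q^*$, then $Q^*\subset P_\gamma(R_l)$.

For a subclass $\square'\subset\square$ in $\cP_{l+1}$, let $m_{\square'}$ be the number of its planks $P_\gamma(R_{l+1})$ that meet $Q^*$. Subclasses with $m_{\square'}=0$ are negligible on $Q$, and we drop them. For the others,
\[
\sum m_{\square'}\leq n_\square\quad\text{and}\quad n_{\square'}\leq m_{\square'}\qquad\text{on }Q^*.
\]
By \eqref{eq:meet}, two of them whose directions differ by $O(s_{l+1})$ are at distance $O(s_{l+1})$. So the functions $\chi\tilde u_{\square'}$ have Fourier supports in boundedly overlapping sectors of aperture $O(s_{l+1})$.

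\textbf{Step 2: Decoupling.} Write $\sum\chi\tilde u_{\square'}$ by Duhamel's formula for $\partial_t+\ii\Phi(D)$, and average over the initial time in $I$. Then \eqref{eq:BD}, H\"older's inequality and Lemma~\ref{lem:freeze} give
\[
\int_Q|u_\square|^q\lesssim R_0^C\Big(\sum m_{\square'}\Big)^{\frac q2-1}\sum m_{\square'}^{1-\frac q2}\int_{Q^*}\big(|u_{\square'}|+T|F_{\square'}|\big)^q .
\]
Summing over $Q$ and $\square$, we see that the terms $u_{\square'}$ contribute $O(R_0^CE_{l+1})$.

By \eqref{eq:approx}, $F_{\square'}$ is a sum of molecules. Hence $|F_{\square'}|\lesssim H^{1/2}n_{\square'}$ and $\|F_{\square'}(t)\|_2^2\lesssim\#\square'$. Moreover $n_{\square'}\lesssim R^C(s_{l+1}/\delta)^{d-1}$, so that $n_{\square'}^{q/2-1}\lesssim R^C/T$. Therefore
\[
T^q\iint|F_{\square'}|^q(Hn_{\square'})^{1-q/2}\lesssim R^CT^{q-1}\#\square'\leq R^C\#\square' .
\]
This proves \eqref{eq:step}.
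\end{proof}

\begin{lemma}[Flux through a Plank]\label{lem:flux}
Let $l<l_*$ and $s=s_l$. Let $\square_1,\square_2\in\cP_{l+1}$ lie in the same class of $\cP_l$ and be at distance at least $s_{l+1}$. Let $I=[t_0,t_0+T]$ with $T\simeq\delta/s$. For $\gamma_0\in\square_2$ and $\cS\subset\square_1$,
\[
\int_{P_{\gamma_0}\cap(I\times\R^d)}|u_\cS|^2\lesssim R^C(\delta/s)^2\,\#\{\gamma\in\cS:\rho_T(\gamma(t_0),\gamma_0(t_0))\lesssim Rs\}.
\]
\end{lemma}

\begin{proof}
We may assume that all planks of $\cS$ meet $P_{\gamma_0}$ over $I$. By \eqref{eq:meet} and Lemma~\ref{lem:motion}(a), these rays are counted on the right-hand side. Since $s/K\gg R\delta$, \eqref{eq:meet} also shows that their directions differ from $\omega_0$ by $\gtrsim s/K$.

Apply Lemma~\ref{lem:freeze} with $\varrho\simeq R$. On the Fourier support of $v$ we have $\omega_*\cdot\nabla\Phi\lesssim-(s/K)^2$. On each line parallel to $\omega_*$, we may therefore use $\Phi$ as a variable. For $f$ with this Fourier support, Plancherel's theorem then gives
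\[
\sup_{\sigma\in\R}\int_\R\int_{y\cdot\omega_*=\sigma}|\ee^{-\ii t\Phi(D)}f|^2\lesssim(K/s)^2\|f\|_2^2 .
\]
Integrate over $|\sigma|\leq R\delta^2$. Duhamel's formula, Lemma~\ref{lem:freeze} and \eqref{eq:bessel} complete the proof.
\end{proof}

\section{Local Smoothing Estimates}\label{sec:smoothing}

\subsection{Sums of Wave Packets}
For coefficients indexed by a sparse family of rays, define the density
\[
\cD:=\sup\Big\{s^{-(d+1)}\sum_{\gamma\in B}|c_\gamma|^2:\ B\text{ a ball of radius }s\in[\delta,1]\Big\}.
\]

\begin{theorem}[Estimate for Wave Packets]\label{thm:packets}
Let $d\geq4$, $p\geq p_d$ and $\kappa>0$. For every sparse family of rays,
\begin{equation}\label{eq:packets}
\int_0^1\!\!\int\Big|\sum c_\gamma\phi_\gamma\Big|^p\dd x\dd t\lesssim\lambda^{p\alpha(p)+\kappa}\,\cD^{\frac p2-1}\sum|c_\gamma|^2 .
\end{equation}
\end{theorem}

The proof rests on the following result, which we prove in Section~\ref{sec:incidence}. Fix a dyadic number $\tau\simeq1/R$, and let $J$ range over the dyadic intervals of length $\tau$ in $[0,1]$.

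\begin{theorem}[Two-Ends Incidence Estimate]\label{thm:incidence}
Let $R^2\delta\leq s\leq1/K$. Let $\square$ be a sparse family of $N$ rays of diameter $O(s)$. Assume that each ball of radius $s'\in[\delta,1]$ contains at most $\cD s'^{\,d+1}$ of them. Then there are a dyadic $T_0\simeq\delta/s$ and a relation $\gamma\sim J$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Each ray is related to $\lessapprox1$ intervals $J$.
\item Consider the triples $(\gamma,\gamma',I)$, where $I$ is a dyadic interval of length $T_0$, the interval $J\supset I$ is related to neither ray, and $\rho_{T_0}(\gamma,\gamma')\lesssim Rs$ at the start of $I$. Their number is
\[
\lesssim R^C\,\cD N\,T_0^{d-k-1}s^{d+1}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:packets}]
\textbf{Step 1: Reductions.} We have $|c_\gamma|^2\lesssim\cD/H$ and $\sum|\phi_\gamma|\lesssim H^{1/2}\lambda^{(d-1)/2}$. So the sum is $O(\lambda^{(d-1)/2}\cD^{1/2})$ pointwise, and it suffices to treat $p=p_d$. By \eqref{eq:pd},
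\[
\mathcal B:=\lambda^{p\alpha(p)}\cD^{\frac p2-1}=(\cD\delta^{-k})^{\frac p2-1}.
\]
Let $\kappa_0$ be the infimum of those $\kappa\geq0$ for which \eqref{eq:packets} holds for all $\Lambda$, all cutoffs and all sparsity constants, with a constant depending on them. It is finite by the triangle inequality. We must show that $\kappa_0=0$. Put $\kappa:=\kappa_0+\eps^2$.

Rays starting in distant unit cubes give essentially disjoint contributions. So we may assume that the family $\cT$ lies in a ball of radius $O(1)$. At the cost of a power of $\log\lambda$, we may also assume $\frac12\leq|c_\gamma|\leq1$. Then $\cD\gtrsim H$, and we use the notation of Section~\ref{sec:decoupling}.

\textbf{Step 2: Short Times.} We claim that for $\cS\subset\cT$ and each $J$,
\begin{equation}\label{eq:short}
\int_J\!\int|u_\cS|^p\lesssim R_0^C(\tau\lambda)^\kappa\,\mathcal B\,\#\cS .
\end{equation}
Apply Proposition~\ref{prop:rep} on $J$, with a wider cutoff $\psi$ and $\theta=\delta\tau^{-1/2}$. By \eqref{eq:bessel} and \eqref{eq:approx}, the new coefficients $c'$ satisfy $\sum|c'|^2\lesssim\#\cS$.

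Let $B$ be a $\rho_\tau$-ball of radius $s\in[\theta,1]$ with centre $(x_0,\omega_0)$, at the time $t'$. An old packet contributes non-negligibly to the coefficients in $B$ only if
\[
|\omega_\gamma-\omega_0|\lesssim s,\qquad |x_\gamma-x_0|\lesssim R_0\tau^{1/2}s,\qquad|(x_\gamma-x_0)\cdot\omega_\gamma|\lesssim R_0\tau s^2 .
\]
This set is covered by $O(R_0^C\tau^{-(d-1)/2})$ balls of radius $\tau^{1/2}s\geq\delta$. By \eqref{eq:bessel}, $\sum_B|c'|^2\lesssim R_0^C\cD\tau s^{d+1}$.

Now dilate $J$ to unit length. The bounds on $g$ are preserved, the frequency becomes $\tau\lambda$, and squared $L^2$ norms are multiplied by $\tau^{-d}$. The new density is thus $O(R_0^C\tau^{1-d}\cD)$. Estimate \eqref{eq:packets} with the exponent $\kappa$ bounds the left-hand side of \eqref{eq:short} by
\[
R_0^C\,\tau^{d+1}(\tau\lambda)^{p\alpha(p)+\kappa}(\tau^{1-d}\cD)^{\frac p2-1}\tau^{-d}\,\#\cS .
\]
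Since $p\alpha(p)=(d-1)(\frac p2-1)-1$, this is \eqref{eq:short}.

\textbf{Step 3: Reduction to Separated Pairs.} We use the dichotomy of Bourgain--Guth \cite{BG}. Fix a point $(t,x)$ and $\square\in\cP_l$. Consider the subclass $\square'\in\cP_{l+1}$ for which $|u_{\square'}|$ is largest. Only $O(1)$ subclasses lie within distance $s_{l+1}$ of it. So either $|u_\square|\lesssim|u_{\square'}|$, or there are two subclasses at distance at least $s_{l+1}$ on which $|u_{\square_i}|\geq K^{-C}|u_\square|$. Iterating, we find
\[
|u_\cT|^p\lesssim K^C\sum_{\square\in\cP_{l_*}}|u_\square|^p+K^C\sum_{l<l_*}\sum_{\square\in\cP_l}\sum_{\square_1,\square_2}\min(|u_{\square_1}|,|u_{\square_2}|)^p ,
\]
where the last sum runs over the $O(K^C)$ separated pairs in $\square$. The first sum has integral $O(R^CH^{p/2-1}\#\cT)=O(R^C\mathcal B\#\cT)$.

Fix $\square\in\cP_l$ and a separated pair, and put $N=\#\square$ and $s=s_l$. Apply Theorem~\ref{thm:incidence} to $\square$. On each $J$, split $u_{\square_i}$ into the packets related to $J$ and the others. By \eqref{eq:short} and property (i), the related parts contribute
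\[
\lessapprox R_0^C(\tau\lambda)^\kappa\mathcal BN
\]
after summation over $J$.

\textbf{Step 4: The Unrelated Parts.} Fix $J$ and let $\cS_i:=\{\gamma\in\square_i:\gamma\not\sim J\}$. Put $u_i:=u_{\cS_i}$, $m:=Hn_{\cS_2}$ and $m_*:=\cD\delta^{-k}\gtrsim H$. Sum Lemma~\ref{lem:flux} over $\gamma_0\in\cS_2$ and over $I\subset J$, and use property (ii). Since
\[
H(\delta/s)^2T_0^{d-k-1}s^{d+1}\simeq\delta^{-k}s^k\leq\delta^{-k},
\]
we obtain $\int_J\int|u_1|^2m\lesssim R^Cm_*N$. Together with \eqref{eq:bessel} and Proposition~\ref{prop:decoupling}, this gives
\[
\int_J\!\int|u_1|^2\Big(1+\frac m{m_*}\Big)+\int_J\!\int|u_2|^qm^{1-\frac q2}\lesssim R^CN .
\]
Write $p=2(1-\vartheta)+q\vartheta$, so that $\vartheta=\frac14(p-2)(d-1)$. By H\"older's inequality,
\begin{equation}\label{eq:holder}
\int_J\!\int\min(|u_1|,|u_2|)^p\lesssim R^CN\,\sup_{m>0}\,m^{\frac p2-1}\Big(1+\frac m{m_*}\Big)^{\vartheta-1}.
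\end{equation}
For $d\geq4$ we have $p_d-2\leq\frac4{d+1}$, which means $\frac p2-1\leq1-\vartheta$. So the supremum is at most $m_*^{p/2-1}=\mathcal B$. There are $O(R)$ intervals $J$.

Altogether, $\iint|u_\cT|^p\lesssim(K^C(\tau\lambda)^\kappa+R^C)\,\mathcal B\,\#\cT$. Hence
\[
\kappa_0\leq\max\big((1-\eps)\kappa_0+C\eps^2,\ C\eps\big),
\]
which gives $\kappa_0\leq C\eps$. Let $\eps\to0$.
\end{proof}

Theorem~\ref{thm:packets} implies the linear estimate
\begin{equation}\label{eq:linear}
\Big\|\sum c_\gamma\phi_\gamma\Big\|_{L^p([0,1]\times\R^d)}\lesssim\lambda^{\alpha}\|c\|_X\qquad(p\geq p_d,\ \alpha>\alpha(p)).
\end{equation}
To see this, restrict again to a ball of radius $O(1)$. Sort the rays by the dyadic size $\cD$ of
\[
\cD_\gamma:=\max_s\,s^{-(d+1)}\sum_{\rho(\gamma,\gamma')\leq s}|c_{\gamma'}|^2 .
\]
Only $O(\log\lambda)$ sizes matter. By doubling, the corresponding subfamily has density $O(\cD)$, and $\sum_\gamma\cD_\gamma^{p/2-1}|c_\gamma|^2\lesssim\sum_s\|c\|_{(s)}^p$.

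\subsection{Proof of Theorem~\ref{thm:main}}\label{sub:main}
The upper bound on $p$ says that $\beta<2$. Let $\Pi_\lambda$, $\lambda\geq\lambda_0$, be dyadic Littlewood--Paley projections. Here $\lambda_0$ is a large constant, and $\Pi_{\lambda_0}$ contains all lower frequencies. Put $u_\lambda:=\Pi_\lambda u$ and
\[
E(t):=\sup_\lambda\lambda^\sigma\big(\|u_\lambda(t)\|_X+\lambda^{-1}\|\partial_tu_\lambda(t)\|_X\big).
\]
For the lowest block, $X$ means $\ell^pL^2$. By Lemma~\ref{lem:norms}(b), $E$ is locally bounded, since the coefficients are smooth, and $E(0)$ is controlled by the right-hand side of \eqref{eq:main}.

For $\lambda>\lambda_0$ let $v^\pm:=(\partial_t\mp\ii A)u_\lambda$. Then
\[
(\partial_t\pm\ii A)v^\pm=h^\pm:=(A^2\Pi_\lambda-\Pi_\lambda P)u\mp\ii(\partial_tA)u_\lambda .
\]
Truncating $1/a$ as before gives an operator in $\sS^{-1}$ that inverts $A$ modulo $\sS^{-1}$. Hence, if $\lambda_0$ is large,
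\begin{equation}\label{eq:elliptic}
\lambda\|u_\lambda\|+\|\partial_tu_\lambda\|\simeq\|v^+\|+\|v^-\|
\end{equation}
both in $X$ and in $L^p$.

We claim that $\|h^\pm(t)\|_X\lesssim\lambda^{1-\sigma}E(t)$. Let $P^\lambda$ be $P$ with its coefficients truncated at frequency $\lambda^{1/2}$. The operators $A^2\Pi_\lambda-\Pi_\lambda P^\lambda$ and $(\partial_tA)\Pi_\lambda$ belong to $\sS^1$, so Lemma~\ref{lem:norms}(c) applies to them. It remains to estimate the terms
\[
\Pi_\lambda\big(g_\nu D_x^2u_\mu+b_\nu D_xu_\mu\big),\qquad\nu\gtrsim\lambda^{1/2},
\]
where the dyadic pieces of the coefficients satisfy $\|g_\nu\|_\infty\lesssim\nu^{-2}$ and $\|b_\nu\|_\infty\lesssim\nu^{-1}$.

If $\nu\ll\lambda$, then $\mu\simeq\lambda$. Lemma~\ref{lem:norms}(c) gives the bound $\lambda^{1-\sigma}(\nu\delta)^{\beta-2}E$, which is summable in $\nu$. If $\nu\gtrsim\lambda$, then $\mu\lesssim\nu$. We estimate in $\ell^pL^2$ and use Lemma~\ref{lem:norms}(b). These terms contribute at most a constant times
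\[
\lambda^{\beta/2}\sum_{\nu\gtrsim\lambda}\sum_{\mu\lesssim\nu}\nu^{-1}\mu^{1-\sigma}E\lesssim\lambda^{\beta/2-\sigma}(\log\lambda)\,E\lesssim\lambda^{1-\sigma}E .
\]
This proves the claim. The same sum shows that $\|\partial_t^2u_{\lambda_0}\|_X\lesssim E$.

The complex conjugate of $v^-$ solves an equation of the same form as $v^+$. On each unit time interval, Proposition~\ref{prop:rep} with $T=1$ and Lemma~\ref{lem:norms}(a) give
\[
\|v^\pm(t)\|_X\lesssim\|v^\pm(t_0)\|_X+\int_{t_0}^t\big(\|v^\pm\|_X+\|h^\pm\|_X\big)\dd t' .
\]
By \eqref{eq:elliptic} and Gronwall's inequality, $E(t)\lesssim E(0)$ on $[0,T_*]$.

Finally, let $\alpha(p)<\alpha'<\alpha$. Proposition~\ref{prop:rep}, Lemma~\ref{lem:norms}(a) and \eqref{eq:linear} give $\|v^\pm\|_{L^p_{t,x}}\lesssim\lambda^{\alpha'+1-\sigma}E(0)$. Thus $\|u_\lambda\|_{L^p_{t,x}}\lesssim\lambda^{\alpha'-\sigma}E(0)$, and for the lowest block this follows from Bernstein's inequality. Summing over $\lambda$ proves \eqref{eq:main}. \qed

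\subsection{Proof of the Corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:manifold}]
By interpolation with the fixed-time estimates of \cite{SSS} for large $p$, it suffices to treat $p=p_d$ and $\alpha\leq1$. Split the solution into half waves, and split their data by a pseudodifferential partition of unity with small microlocal supports. By Egorov's theorem, each piece is supported at time $t\in[0,T_*]$ in a small ball around the point $c(t)$ of a fixed geodesic $c$, up to a smoothing operator applied to the data.

Fermi coordinates along $c$ give a local diffeomorphism from a tube in $\R^d$ to $M$. Pull back the metric and extend it to a smooth metric on $\R^d$ that is Euclidean at infinity. The localized piece lifts to a solution with a smooth, compactly supported forcing term. Theorem~\ref{thm:main} with $\sigma=\alpha$ and Duhamel's formula complete the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:structured}]
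Let $m^0_t(\xi)$ and $m^1_t(\xi)$ solve $D_t^2m=(\sum_jb_j(t)\xi_j^2)m$ with data $(1,0)$ and $(0,1)$. They are smooth in $\xi$. Let $(\psi_\lambda)$ be an inhomogeneous dyadic partition of unity, and let $\alpha(p)<\alpha'<\alpha$. Theorem~\ref{thm:main} with $g=\mathrm{diag}(b_j(t))$ gives
\[
\|(m^i_t\psi_\lambda)(D)f\|_{L^p([0,T_*]\times\R^d)}\lesssim\lambda^{\alpha'-i}\|f\|_p,\qquad i=0,1 .
\]
By \cite[Proposition~2.1]{FM}, $\ii\sqrt{\mathbf L}=\ii(\sqrt{L_1},\dots,\sqrt{L_d})$ generates a bounded $d$-parameter group on $L^p$. The transference principle of Coifman--Weiss \cite{CW} bounds the average of such a group against an $L^1$ kernel by the $L^p$ norm of the corresponding convolution operator. Its proof applies unchanged to kernels with values in $L^p(0,T_*)$. So the estimate above holds with $\sqrt{\mathbf L}$ in place of $D$, in the Phillips calculus of \cite{FM}. Since
\[
u=\sum_\lambda(m_t^0\psi_\lambda)(\sqrt{\mathbf L})u_0+(m_t^1\psi_\lambda)(\sqrt{\mathbf L})u_1,
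\]
summation over $\lambda$ gives the claim.
\end{proof}

\section{Incidence Estimate}\label{sec:incidence}

In this section we prove Theorem~\ref{thm:incidence}. We need two lemmas. A finite set is called \emph{uniform} for a list of maps if, for each map, its nonempty fibres have the same size up to a factor $\lessapprox1$.

\begin{lemma}[Uniform Pieces]\label{lem:uniform}
A set $\cI$ with at most $\lambda^C$ elements, equipped with $m=O(1)$ maps, can be partitioned into $\lessapprox1$ uniform sets.
\end{lemma}

\begin{proof}
Choose $\cI_1\subset\cI$ with $\#\cI_1\gtrapprox\#\cI$ on which, for each map, the size of the fibre in $\cI$ is constant up to a factor $2$. Repeatedly delete from $\cI_1$ any fibre whose remaining part is smaller than $\#\cI_1/(2m\#\cI)$ times its size in $\cI$. At most half of $\cI_1$ is deleted, and what remains is uniform. Remove this set from $\cI$ and repeat. The process ends after $\lessapprox1$ rounds.
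\end{proof}

\begin{lemma}[Points on Euclidean Lines]\label{lem:euclid}
Let $n\geq k+1$. Let $0<\sa\leq k+1$ and $0<\sbb\leq1$ satisfy $\sa+\sbb\geq k+1+\eps$. Let $L$ be large and $A\geq L^{\eps^2}$. Let $X=(t,y)\in\R^{1+n}$ and $\ell=(y_0,w)\in\R^{2n}$ be random variables. Let $G$ be an event with $\PP(G)\geq\frac12$, on which they are bounded by $A$ and $|y-y_0-tw|\leq A/L$. Assume that for all balls $B_r$ and intervals $I_r$ of radius $r\in[1/L,1]$,
\begin{equation}\label{eq:frostman}
\PP(G,\ w\in B_r\mid X)\leq Ar^{\sa},\qquad \PP(G,\ t\in I_r\mid\ell)\leq Ar^{\sbb}.
\end{equation}
Then at least $A^{-C/\eps}L^{k+1+\sbb}$ balls of radius $1/L$ are needed to cover the values of $X$ on $G$.
\end{lemma}

\begin{proof}
We freely replace $A$ by $A^C$, which absorbs constants and powers of $\log L$. After a rescaling, the variables are bounded by $1$ and $|y-y_0-tw|\leq1/L$ on $G$.

\textbf{Step 1: Reduction to $n=k+1$.} Let $\Pi\colon\R^n\to\R^{k+1}$ be a random orthogonal projection. The probability that $|\Pi(w-w')|\leq r$ is $O(\min(1,r/|w-w'|)^{k+1})$. Let $w,w'$ be independent given $X$. By \eqref{eq:frostman} and $\sa\leq k+1$, the probability that both outcomes lie in $G$ and $|\Pi(w-w')|\leq r$ is $O(Ar^{\sa}\log L)$.

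By Markov's inequality we can fix $\Pi$ and delete a small part of $G$, so that the first bound in \eqref{eq:frostman} holds for $\Pi w$, with $A^3$ in place of $A$. Both bounds persist when we condition only on the projected variables. Projection does not increase covering numbers. So we may assume $n=k+1$ and $\PP(G)\geq\frac14$.

\textbf{Step 2: Pigeonholing.} Let $r$ range over $O(\eps^{-2})$ dyadic scales from $\simeq1/L$ to $1$, with consecutive ratios $O(A)$. Let $X_r$ and $\ell_r$ be the dyadic cubes of side $r$ that contain $X$ and $\ell$. There is an event $E\subset G$, with $\PP(E)\geq(\log L)^{-C_\eps}$, such that for each $r$ the cubes $Q=X_r$ and $Q'=\ell_r$ occurring on $E$ satisfy
\[
\PP(X_r=Q)\simeq\mu_r,\qquad\PP(\ell_r=Q')\simeq\nu_r,\qquad\PP(G,\ X_r=Q,\ \ell_r=Q')\simeq\pi_r
\]
for some numbers $\mu_r,\nu_r,\pi_r$. By \eqref{eq:frostman},
\begin{equation}\label{eq:pi}
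\pi_r\leq A^Cr^{\sa}\mu_r,\qquad\pi_r\leq A^Cr^{\sbb}\nu_r .
\end{equation}
Put $\Theta_r:=r^{-n}\mu_r\nu_r/\pi_r$. Since $E$ is covered by $O(r^{-C})$ pairs of cubes, $\Theta_r\leq Ar^{-C}$.

Let $\mu$ and $\nu$ be the laws of $X$ and $\ell$ restricted to $E$. The cubes with $\mu(Q)\ll\PP(E)\mu_r$ or $\nu(Q')\ll\PP(E)\nu_r$ carry at most half of $E$. The rest of $E$ occupies $\gtrsim\PP(E)/\pi_r$ pairs $(Q,Q')$. Hence
\begin{equation}\label{eq:lower}
\Theta_r\leq A^Cr^{-n}\,(\mu\otimes\nu)\{|y-y_0-tw|\lesssim r\}.
\end{equation}

\textbf{Step 3: The Fourier Estimate.} Majorize the indicator function in \eqref{eq:lower} by $\chi(w)\varphi((y-y_0-tw)/r)$, where $\chi,\varphi\geq0$ are Schwartz functions with compact Fourier support. Split $r^{-n}\varphi(\cdot/r)$ into a piece of frequency $O(1)$, which contributes $O(1)$, and pieces $\varphi_\varrho$ of frequency $1/\varrho$, where $r\lesssim\varrho\leq1$. Put
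\[
f_\varrho(y_0,w):=\chi(w)\int\varphi_\varrho(y-y_0-tw)\dd\mu(t,y).
\]
Let $\mu^*_\varrho$ and $\nu^*_\varrho$ be the largest masses of cubes of side $\varrho$. We apply Plancherel's theorem in $y_0$ and then use $-w\cdot\xi$ as a variable of integration. This gives
\[
\|f_\varrho\|_2^2\lesssim\iint_{|\xi|\simeq1/\varrho}\chi(w)^2|\widehat\mu(-w\cdot\xi,\xi)|^2\dd\xi\dd w\lesssim\varrho\cdot\varrho^{-(n+1)}\mu^*_\varrho .
\]
Since $t$ is bounded, $f_\varrho$ has frequencies $O(1/\varrho)$ in all variables. So $\nu$ may be mollified at scale $\varrho$, and
\[
\Big|\int f_\varrho\dd\nu\Big|\lesssim\|f_\varrho\|_2\,(\varrho^{-2n}\nu^*_\varrho)^{1/2}\lesssim\varrho^{-3n/2}(\mu^*_\varrho\nu^*_\varrho)^{1/2}.
\]
Round $\varrho$ up to one of the chosen scales. By \eqref{eq:pi}, $(\mu_\varrho\nu_\varrho)^{1/2}\leq A^C\varrho^{n+(\sa+\sbb)/2}\Theta_\varrho$. Since $\sa+\sbb\geq n+\eps$, we conclude that
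\[
\Theta_r\leq A^C\big(1+\max_\varrho\varrho^{\eps/2}\Theta_\varrho\big).
\]
Choose $r$ so that $\Theta_r$ is maximal. The scales $\varrho\leq A^{-C/\eps}$ can be absorbed into the left-hand side. For the other scales we use $\Theta_\varrho\leq A\varrho^{-C}$. Thus $\Theta_r\leq A^{C/\eps}$ for all $r$. At the smallest scale, \eqref{eq:pi} gives
\[
\mu_r=\Theta_rr^n\pi_r/\nu_r\leq A^{C/\eps}L^{-(k+1+\sbb)},
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:incidence}]
\textbf{Step 1: Cells and Uniform Pieces.} Let $N_0:=\eps^{-6(\eps^{-11}+1)}$. Choose $T_0\simeq\delta/s$ of the form $M_0^{-N_0}$, with $M_0$ a power of $2$. Below, $T$ and $s'/s$ range over the powers of $M_0$ in $[T_0,1]$. Let $\cI$ be the set of pairs $(\gamma,t)$ with $\gamma\in\square$ and $t\in T_0\mathbb Z\cap[0,1)$. To $(\gamma,t)$ we attach the following labels:
\begin{itemize}
\item the ray $\gamma$;
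\item the left endpoints $t_T$ and $t_\tau$ of the dyadic intervals of length $T$ and $\tau$ that contain $t$;
\item the \emph{cell} $\bQ(T,s')$, which consists of $t_T$ and the part containing $\gamma(t_T)$ in a fixed partition of $Z$ into sets comparable to $\rho_T$-balls of radius $s'$;
\item the cap containing $\omega_\gamma(t_T)$ in a fixed partition of $S^{d-1}$ into caps of radius $s'$.
\end{itemize}
Each cell has a central ray, which passes through a fixed point of it. By Lemma~\ref{lem:uniform}, we can split $\cI$ into $\lessapprox1$ pieces that are uniform for all tuples of labels. On such a piece, the number of values of one tuple given another does not depend on the given value, and the conditional distribution is uniform, up to factors $\lessapprox1$.

Suppose that in some piece there is a ray with at most three values of $t_\tau$. Then all rays of this piece have $\lessapprox1$ values, and we relate them to the corresponding intervals $J$. This defines the relation and gives (i). The remaining pieces are \emph{two-ended}: every $(\gamma,t)$ has a partner $(\gamma,t^*)$ in the same piece with $|t-t^*|\geq\tau$.

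Fix a two-ended piece $\cI'$. From now on all counts refer to $\cI'$. Let $n(T,s')$ be the largest number of rays in a cell $\bQ(T,s')$. Define
\[
F(T,s'):=\log\frac{n(T,s')}{T^ds'^{\,d+1}},\qquad
\sx[T,T']:=\log\frac{\#\{(\gamma,t_T)\}}{\#\{(\gamma,t_{T'})\}}\in\Big[0,\log\frac{T'}T\Big]\quad(T\leq T').
\]
By doubling and the Cauchy--Schwarz inequality, the number of triples in (ii) is $\lessapprox R^C\max_{\cI'}n(T_0,s)\#\cI'$. Also $\#\cI'\leq N\ee^{\sx[T_0,1]}$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
F(T_0,s)\leq\log\cD+(k+1)\log(1/T_0)-\sx[T_0,1]+C\eps\log\lambda .
\end{equation}
We shall make $O(1)$ steps, and we suppress additive errors $O(\log\log\lambda)$.

\textbf{Step 2: Two Moves.} Let $T<T'$, and write $\Delta:=\log(T'/T)$ and $\sx:=\sx[T,T']$.

A \emph{narrow move} goes from $(T,s')$ to $(T',s'T/T')$. Let $\ee^\Omega$ be the number of caps of radius $s'T/T'$ per cell $\bQ(T,s')$. A cell and a cap determine the new cell up to $O(T'/T)$ choices, since only its position along $\omega$ is undetermined. Hence
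\begin{equation}\label{eq:narrow}
F(T,s')\leq F(T',s'T/T')+\Omega .
\end{equation}

A \emph{broad move} goes from $(T,s')$ to $(T',s')$. Let $S$ be the number of small cells $\bQ(T,s')$ per large cell $\bQ(T',s')$. Each small cell occurs with $O(1)$ large cells, by Lemma~\ref{lem:motion}(a). Counting the pairs $(\gamma,t_T)$ and $(\gamma,t_{T'})$ by cells gives
\begin{equation}\label{eq:broad}
F(T,s')\leq F(T',s')+d\Delta+\sx-\log S .
\end{equation}

Define the \emph{excess} of a move as $F_{\rm old}-F_{\rm new}-(k+1)\Delta+\sx$. Since $d\leq2k+2$, the excess is at most
\begin{equation}\label{eq:excess}
\Omega-(k+1)\Delta+\sx\quad\text{(narrow)},\qquad(k+1)\Delta+2\sx-\log S\quad\text{(broad)}.
\end{equation}
In particular, every broad move has excess at most $C\Delta$. The product $Ts'$ does not decrease under either move. So a chain of moves from $(T_0,s)$ to $T=1$ ends with $s'\gtrsim\delta$, where $F(1,s')\leq\log\cD$ by hypothesis. To prove \eqref{eq:goal}, it suffices to find such a chain with total excess at most $C\eps\log\lambda$.

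\textbf{Step 3: Choice of Windows.} At level $i$, divide the range of $\log T$ into $\eps^{-6i}$ equal intervals. Let $f_i$ be the step function equal to the slope $\sx/\Delta$ on each of them. The $f_i$ form a martingale with values in $[0,1]$, for normalized Lebesgue measure. So $\|f_{i+1}-f_i\|_2^2\leq\eps^{11}$ for some $1\leq i\leq\eps^{-11}$.

Call the intervals of level $i$ \emph{windows}. Let $\log M$ be the length of an interval of level $i+1$, and put $L:=M^{\eps^{-2}}$. A window then has length $\eps^{-4}\log L$, and $L\leq K$. Call a window \emph{regular} if the following hold:
\begin{itemize}
\item it is not the last window;
\item its slope $\sbb$ is at least $\eps$;
\item $|f_{i+1}-\sbb|\leq\eps^2$ throughout the window.
\end{itemize}
The windows that violate the third condition make up at most an $\eps$ fraction of the range. Hence the sum of $\sx$ over all irregular windows is at most $C\eps\log\lambda$.

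\textbf{Step 4: Irregular Windows.} We cross each maximal run $[T,T']$ of irregular windows in one move. Let $M_*:=M$ if the run is followed by a regular window, and $M_*:=1/\tau$ if $T'=1$. Every $(\gamma,t)$ has a partner $(\gamma,t^*)$ with
\[
T'/M_*\leq|t-t^*|\leq M_*T' .
\]
In the first case this holds because $\sx[T',MT']\geq\frac\eps2\log M$. In the second case it is the two-ends property.

Fix a small cell and choose one element $(\gamma,t)$ for each of its $\ee^\Omega$ caps. Suppose that the partners of two of them lie in the same small cell. Then the two rays are within $O(Ts')$ of each other at two times that are $T'/M_*$ apart. By Lemma~\ref{lem:motion}(b), their directions differ by $O(M_*s'T/T')$. So the partners occupy $\gtrsim M_*^{-C}\ee^\Omega$ small cells. These occur with $O(M_*^C)$ large cells. Therefore $\log S\geq\Omega-C\log M_*$.

If $\Omega\leq(k+1)\Delta$ we make the narrow move, and otherwise the broad one. By \eqref{eq:excess}, the excess is at most $2\sx+C\log M_*$. The sum over all runs is at most $C\eps\log\lambda$.

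\textbf{Step 5: Regular Windows.} Consider a window of slope $\sbb$, and put $\sa:=k+1-\sbb+\eps\in[1,k+1]$. We show that it can be crossed with excess at most $C\eps$ times its length. A remainder of length at most $\log L$ may be crossed by a broad move, at an acceptable cost.

As long as there is a narrow move of ratio $M^j\leq L$, $j\geq1$, with $\Omega\leq\sa\Delta$, we make it. Its excess is at most $2\eps\Delta$. Suppose that this process stops at $(T_1,s')$. Let $(\gamma,t)$ be uniformly distributed in $\cI'$, and let $\bQ_1:=\bQ(T_1,s')$ be its cell. Since no narrow move is available, uniformity gives
\begin{equation}\label{eq:directions}
\PP\big(\omega_\gamma(t_{T_1})\in B_{rs'}\mid\bQ_1\big)\leq L^{C\eps^2}r^{\sa}\qquad(1/L\leq r\leq1)
\end{equation}
for all caps $B_{rs'}$ of radius $rs'$.

We cross the rest of the window by broad moves from $T_l$ to $T_{l+1}:=LT_l$. Since the window is regular, every interval $I$ of length $rT_{l+1}$ satisfies
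\begin{equation}\label{eq:times}
\PP\big(t_{T_l}\in I\mid\gamma,t_{T_{l+1}}\big)\leq L^{C\eps^2}r^{\sbb}\qquad(1/L\leq r\leq1).
\end{equation}

Let $(\gamma',t')$ be a copy of $(\gamma,t)$ that is conditionally independent given $\bQ_1$. Let $v$ be the vector $(\omega_{\gamma'}-\omega_\gamma)(t_{T_1})/s'$, rounded to $L^{-1}\mathbb Z^d$. It takes $O(L^d)$ values. By the chain rule, the conditional mutual informations
\[
\mathsf I_l:=\mathsf I(t_{T_l};v\mid\gamma,t_{T_{l+1}})
\]
have sum at most $C\log L$. So $\mathsf I_l\leq\eps^2\log L$ for all but $C\eps^{-2}$ indices $l$. The exceptional moves make up a $C\eps^2$ fraction of the window, and their excess is acceptable. For every other $l$ we shall prove
\begin{equation}\label{eq:many}
\log S\geq(k+1+\sbb-C\eps)\log L+\sx[T_l,T_{l+1}].
\end{equation}
Since $\sx[T_l,T_{l+1}]\leq(\sbb+\eps^2)\log L$, \eqref{eq:excess} then bounds the excess of this move by $C\eps\log L$. This will complete the proof.

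\textbf{Step 6: Proof of \eqref{eq:many}.} Write $T:=T_{l+1}$, and note that $T,s'\leq1/L$. Let $\bR$ be the cell of type $(T,s')$ that contains the central ray of $\bQ_1$. Let $(x_0,\omega_0)$ be the central ray of $\bR$, and let $t_0:=t_T$. The matrix $\mathsf A:=\nabla_\xi^2a(t_0,x_0(t_0),\omega_0(t_0))$ has kernel $\R\omega_0(t_0)$. It is positive definite on the orthogonal complement, which we identify with $\R^{d-1}$.

Take a ray at $\rho_T$-distance $O(s')$ from $(x_0,\omega_0)$, and let $y,\zeta,r$ be its relative coordinates. By \eqref{eq:relative}, for $|t-t_0|\leq T$,
\begin{gather*}
\zeta(t)=\zeta(t_0)+O(s'/L),\qquad r(t)=r(t_0)+O(Ts'^2/L),\\
y(t)=y(t_0)+(t-t_0)\mathsf A\zeta(t_0)+O(Ts'/L).
\end{gather*}
Also $y\cdot\omega_0=r-\frac12y\cdot\zeta$. Introduce the coordinates
\[
(\hat t,\hat y,\hat r):=\Big(\frac{t-t_0}T,\ \frac{\mathsf A^{-1/2}y}{Ts'},\ -\frac{2y\cdot\omega_0(t)}{Ts'^2}\Big)\in\R\times\R^{d-1}\times\R ,
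\]
where $\mathsf A^{-1/2}$ is taken to be zero on the kernel. In these coordinates the ray stays within $O(1/L)$ of a line with direction
\[
(1,w,|w|^2),\qquad w:=\mathsf A^{1/2}\zeta(t_0)/s' .
\]
A small cell $\bQ(T_l,s')$ determines a point up to $O(1/L)$.

Let $w$ be the slope of $\gamma$, and let $w'$ be the slope of $\gamma'$ rounded to $L^{-1}\mathbb Z^{d-1}$. Let $X$ be the position of the central ray of $\bQ_1$ at time $t_{T_1}$. It lies within $O(1/L)$ of both lines. We project along the direction of $\gamma'$:
\[
\pi(\hat t,\hat y,\hat r):=\big(\hat r-2w'\cdot\hat y+|w'|^2\hat t,\ \ \hat y-\hat tw'\big)\in\R\times\R^{d-1}.
\]
The line of $\gamma$ is mapped to a line $\ell$ with direction $(|w-w'|^2,w-w')$. We regard the first coordinate as the new time. Along $\ell$ it equals $|w-w'|^2\hat t$ plus a constant, and the slope of $\ell$ is $(w-w')/|w-w'|^2$.

Put $V:=(\bR,w')$. Given $\gamma$, $t_T$ and $v$, it has $O(1)$ possible values. So the random variable
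\[
\iota:=\log\frac{\PP(V\mid\gamma,t_{T_l})}{\PP(V\mid\gamma,t_T)},
\]
evaluated at the actual value of $V$, has mean at most $\mathsf I_l+O(1)$. Its negative part has mean at most $1$, because $\PP(\iota<-u)\leq\ee^{-u}$. By Markov's inequality and \eqref{eq:directions}, the event
\[
G:=\{\iota\leq C\eps^2\log L,\ \ |w-w'|\geq L^{-C\eps^2}\}
\]
has probability at least $\frac12$ if $C$ is large. Fix a value of $V$ for which $\PP(G\mid V)\geq\frac12$, and condition on it.

We check the hypotheses of Lemma~\ref{lem:euclid} for $\pi X$ and $\ell$, with $n=d-1\geq k+1$ and $A=L^{C\eps^2}$.
\begin{itemize}
\item The pair $(\bQ_1,\gamma')$ determines $V$ and $\pi X$. Given this pair, $\gamma$ satisfies \eqref{eq:directions}, by conditional independence. On $G$, the map $w\mapsto(w-w')/|w-w'|^2$ is bi-Lipschitz with constant $L^{C\eps^2}$. This gives the first bound in \eqref{eq:frostman}.
\item The pair $(\gamma,V)$ determines $\ell$ and $t_T$. By Bayes' rule, the law of $t_{T_l}$ given $(\gamma,V)$ is, on $G$, at most $L^{C\eps^2}$ times its law given $(\gamma,t_T)$. So \eqref{eq:times} gives the second bound in \eqref{eq:frostman}.
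\end{itemize}
Hence $\pi X$ takes at least $L^{k+1+\sbb-C\eps}$ values that are separated by a large multiple of $1/L$.

Each of these values comes with an element $(\gamma',t')\in\cI'$ whose line is projected by $\pi$ to within $O(1/L)$ of that value. By uniformity, $\gamma'$ occurs in $\gtrapprox\ee^{\sx[T_l,T]}$ different intervals of length $T_l$ inside $[t_0,t_0+T)$. This gives as many small cells, all of which project to within $O(1/L)$ of the same value. Separated values therefore give disjoint collections of small cells. All these cells occur with one of $O(1)$ large cells near $\bR$. This proves \eqref{eq:many}, and with it the theorem.
\end{proof}

\end{document}
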